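\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small]{titlesec}
\usepackage[textwidth=16.5cm,textheight=21cm]{geometry}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{thm*}{Main Theorem}
\newtheorem{propx}{Proposition}
\newtheorem{corx}{Corollary}
\renewcommand{\thepropx}{\Alph{propx}}
\renewcommand{\thecorx}{\Alph{corx}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ol}{\overline}

\title{Local Connectivity in Parabolic and Attracting Slices of Polynomials}
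\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the curves of polynomials of degree $d\geq3$ on which $d-2$ cycles have prescribed periods and prescribed attracting or parabolic multipliers. They include the cubic slices $Per_n(e^{2\pi ip/q})$ of all periods. We prove that the whole connectedness locus of such a curve is locally connected at every parameter that is not infinitely renormalizable. It is locally connected everywhere if and only if the Mandelbrot set is. Unconditionally, parabolic and hyperbolic components have locally connected closures, and so do connected chains of parabolic components, such as the central part of $Per_1(e^{2\pi ip/q})$.
\end{abstract}

\section{Introduction}

Yoccoz proved that the Mandelbrot set $\M$ is locally connected at every parameter that is not infinitely renormalizable \cite{Hu}. The MLC conjecture asks for the same at the remaining parameters. In degree three the connectedness locus is not locally connected \cite{La}, so an analogue has to be sought on curves where only one critical point is free. For the curve $Per_1(\lambda)=\{\lambda z+az^2+z^3\}$ with $\lambda$ a root of unity, R.~Zhang \cite{Z2} proved that the parabolic components are Jordan domains. He also proved that a certain subset of the connectedness locus, its central part $\mathcal K_\lambda$, is locally connected. Here we treat the whole locus, for cycles of any period and in any degree.

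Fix $d\geq3$, periods $n_1,\dots,n_{d-2}\geq1$, and multipliers $\lambda_1,\dots,\lambda_{d-2}$, each of which lies in $\D$ or is a root of unity. Let $\cV^\circ$ be the set of monic centered polynomials of degree $d$ that have $d-2$ distinct cycles with these periods and multipliers. Its closure $\cV$ is an algebraic set.

\begin{definition*}
A \textbf{slice} $\Lambda$ is the normalization of a one-dimensional irreducible component of $\cV$. We write $f_a$ for the polynomial at $a\in\Lambda$, and put
\[\cC=\{a\in\Lambda;\ \text{the Julia set of $f_a$ is connected}\},\qquad \cB=\partial\cC.\]
\end{definition*}

For $d=3$ the slices are the components of the curves $Per_n(\lambda)$. For $n=1$ one gets the $a$-plane above. A set is \emph{locally connected at a point} if the point has arbitrarily small connected neighborhoods in it. A parameter $a$ is \emph{infinitely renormalizable} if, for infinitely many $p$, the map $f_a^p$ has a quadratic-like restriction with connected Julia set. Fibers of $\M$ are recalled in (T7) of the Appendix.

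\begin{thm*}
Let $\Lambda$ be a slice. Then $\cC$ has finitely many components. Let $L$ be one of them or, more generally, any continuum in $\Lambda$ with $\partial L\subset\cB$.
\begin{enumerate}
\item $L$ is locally connected at each of its points that is not infinitely renormalizable.
\item If $L$ is not locally connected at $b$, then $f_b$ has quadratic-like restrictions of arbitrarily large period that straighten to points of $\M$ with non-trivial fibers.
\item $\cC$ is locally connected if and only if $\M$ is locally connected.
\end{enumerate}
\end{thm*}

We do not prove MLC. By (3), the exception in (1) cannot be removed on any slice without proving it. Some restriction on the multipliers is also needed: for Cremer multipliers the bifurcation locus of $Per_1(\lambda)$ is not locally connected \cite{BuH}.

Call a component of the interior of $\cC$ \textbf{tame} if, for its maps, all critical points lie in attracting or parabolic basins. These are the hyperbolic components and the parabolic components. Let $\cH$ be the set of $a$ such that every critical orbit converges to, or lands on, the cycle of a point $z$ with $f_a^{n_i}(z)=z$ and $(f_a^{n_i})'(z)=\lambda_i$ for some $i$. The following consequence does not depend on MLC.

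\begin{corx}\label{cor.A}
Let $A\subset\Lambda$ be a connected union of tame components and of points of $\cH\cap\cB$. Then $\ol A$ is locally connected, and so is every continuum in $\ol A\cap\cB$. If $\Lambda\cong\C$, every tame component is a Jordan domain.
\end{corx}

The central part $\mathcal K_\lambda$, as constructed in \cite[\S6.4]{Z2}, is such a set $\ol A$. So Corollary \ref{cor.A} contains the Jordan domain and local connectivity assertions of the Main Theorem of \cite{Z2}, with an independent proof. That theorem also says that $\mathcal K_\lambda$ is full and, off a curve, doubly covers part of a quadratic filled Julia set. This description belongs to period one, and we do not extend it.

Already in $Per_1(e^{2\pi ip/q})$ our theorem goes beyond \cite{Z1,Z2}. There, local connectivity of $\cC$ is obtained at non-renormalizable and certain special parameters outside the double parabolic wakes. We also cover these wakes, where the parabolic Mandelbrot set \cite{PR} appears, as well as all finitely renormalizable parameters and all parameters with an additional neutral cycle. For superattracting cubic slices, the closest results are those of Faught \cite{Fa} and Roesch \cite{Ro} in period one, and X.~Wang's theorem \cite{Wa} that hyperbolic components are Jordan domains in every period. Kozlovski and van Strien \cite{KvS} proved rigidity of non-renormalizable polynomials without neutral cycles, and it is suggested in \cite{DR} that their methods should adapt to parabolic cycles. Puzzles that cut through parabolic basins are used in \cite{PR,RY,Z2}. Siegel slices of bounded type, which we do not consider, are studied by Yang and Zhang \cite{YZ}.

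\paragraph{Strategy of the proof.}
The approach of \cite{Z2} needs a global map of the slice, with the landing pattern of its parameter rays. We know of no such map in general and do not construct one. Instead we use a classical fact \cite{Wh}: where local connectivity fails, pairwise disjoint continua converge to a non-degenerate continuum $\cX$. This helps in three ways.
\begin{itemize}
\item Parameter puzzle pieces meet $\cB$ in sets with finite boundary. So the combinatorics is constant on $\cX$ outside a countable set, and only local holomorphic motions are needed.
\item $\cX$ is uncountable. So we can first work away from the Misiurewicz and degenerate parabolic parameters, and exclude these afterwards by a separation argument (Lemma \ref{lem.sep}).
\item Two points of $\cX$ that are not infinitely renormalizable would be quasiconformally conjugate (Proposition \ref{prop.rigid}). This is impossible on $\cB$.
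\end{itemize}
The rigidity argument adapts known tools: the Yoccoz puzzle, the divergence of moduli of Branner and Hubbard \cite{BH2}, an extension property of first entry maps that goes back to Martens \cite{Ma}, and the spreading of quasiconformal maps as in \cite{KSS,AKLS}. The treatment of neutral cycles follows Yoccoz \cite{Hu}.

\paragraph{Outline of the paper.}
Section \ref{sec.prep} isolates a countable set of exceptional parameters. Section \ref{sec.dyn} builds dynamical puzzles. Section \ref{sec.par} builds parameter puzzles and proves rigidity. Section \ref{sec.loc} proves the Main Theorem and Corollary \ref{cor.A}. The Appendix states the results (T1)--(T8) that we quote. For basic facts on polynomial dynamics we refer to \cite{DH1,Mi}.

\section{Preparations}\label{sec.prep}

Fix a slice $\Lambda$. It is a non-compact algebraic curve, and $a\mapsto f_a$ is proper. Hence $\cC$ is compact \cite{BH1}.

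\subsection{The prescribed cycles}

Call $a$ \emph{regular} if $f_a$ belongs to $\cV^\circ$ and is a smooth point of $\cV$. All but finitely many parameters are regular. If $a$ is regular, no other parameter gives $f_a$, and $\Lambda$ near $a$ is identified with $\cV$ near $f_a$. Parabolic multipliers are invariant under orientation preserving conjugacies. So a quasiconformal deformation that is conformal near the attracting cycles does not leave $\cV^\circ$.

Let $\nu(a)$ be the number of cycles of bounded attracting or parabolic immediate basins of $f_a$. Each such cycle contains a critical point, whose orbit is infinite in the parabolic case. Thus $\nu(a)\leq d-1$. Let $\kappa$ be the number of roots of unity among the $\lambda_i$, and let $q_i$ be their orders. Put $N_0=\max n_iq_i$, or $N_0=1$ if $\kappa=0$.

\begin{lemma}\label{lem.persist}
Every $f_b$ has $d-2-\kappa$ distinct cycles whose multipliers are the $\lambda_i\in\D$, and at least $\kappa$ cycles of parabolic basins of period at most $N_0$. If $\nu(b)=d-2$, its attracting and parabolic cycles move holomorphically near $b$, with constant periods, multipliers and numbers of petals.
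\end{lemma}

\begin{proof}
Take regular parameters $a_j\to b$, $a_j\neq b$, along which the prescribed cycles converge. By the implicit function theorem, the attracting ones converge to distinct cycles with the same periods and multipliers.

Let $x$ be a limit point of the parabolic ones. Let $m$ be its period, $q$ the order of its multiplier $\omega$, and $\mu q$ its number of petals. The cycle of $x$ then carries $\mu$ cycles of basins, of period $mq$. Let $I$ index the prescribed cycles that converge to the cycle of $x$. For $i\in I$, exactly $l_i=n_i/m$ points of the $i$-th cycle tend to $x$, and $\lambda_i=\omega^{l_i}$. Hence $l_iq_i=\operatorname{lcm}(l_i,q)\geq q$, and $mq\leq N_0$.

Let $N$ be a common multiple of the $n_iq_i$. Then $f_b^N(z)-z$ vanishes to order $\mu q+1$ at $x$, while $f_{a_j}^N(z)-z$ vanishes to order at least $q_i+1$ on the $i$-th cycle. By Rouch\'e's theorem,
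\[\mu q+1\ \geq\ \sum_{i\in I}l_i(q_i+1)\ \geq\ |I|\,q+\sum_{i\in I}l_i.\]
So $\mu\geq|I|$, with equality only if $I=\{i\}$ and $l_i=1$. This proves the first assertion.

If $\nu(b)=d-2$, equality holds for every $x$. So $\mu=1$, $m=n_i$ and $\omega=\lambda_i$. A cycle with $\lambda_i\neq1$ continues holomorphically, and its multiplier is constant because it equals $\lambda_i$ at every $a_j$. If $\lambda_i=1$, then $x$ is a double fixed point of $f_b^m$. The local discriminant vanishes at every $a_j$, hence identically, so the double point persists. Finally, $\mu=1$ is an open condition.
\end{proof}

\begin{lemma}\label{lem.comp}
$\cC$ has finitely many components. A relatively compact domain with boundary in $\cC$ is contained in $\cC$.
\end{lemma}

\begin{proof}
Let $G(a)$ be the largest escape rate of a critical point of $f_a$. It is continuous, proper and subharmonic, with zero set $\cC$ \cite{BH1}. The maximum principle gives the second assertion.

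Outside $\cC$ exactly one critical point escapes and it is simple, by Lemma \ref{lem.persist}. So $G$ is harmonic there. The stretching deformation of \cite{BH1} stays in $\cV^\circ$ and multiplies $G$ by its parameter. Hence $dG\neq0$ at regular parameters outside $\cC$, and $G$ has finitely many critical points there. For small $t>0$ the compact surfaces $\{G\leq t\}$ therefore retract by deformation onto one another. Their intersection $\cC$ has the same finite number of components.
\end{proof}

\subsection{Exceptional and ordinary parameters}

Let $\cE_N$ be the set of $a$ for which one of the following holds:
\begin{itemize}
\item[(a)] a critical point lands, in at most $N$ steps, on a repelling or parabolic cycle of period at most $N$;
\item[(b)] there are more than $\kappa$ cycles of parabolic basins of period at most $N$.
\end{itemize}
Put $\cE=\bigcup_N\cE_N$. By Lemma \ref{lem.persist}, all critical orbits of $f_a$ converge to cycles when $a\in\cE$. Here and below, convergence includes landing.

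\begin{lemma}\label{lem.finite}
Each $\cE_N$ is finite.
\end{lemma}

\begin{proof}
Weaken (a) by asking only that the multiplier of the cycle differ from all the $\lambda_i\in\D$. Both conditions then define constructible subsets of $\Lambda$. By Lemma \ref{lem.persist}, each provides $d-1$ distinct critical points with bounded orbits, so these subsets lie in $\cC$. A constructible subset of $\Lambda$ is finite or has finite complement. The second case is impossible because $\cC$ is compact.
\end{proof}

Let $b\in\cB\setminus\cE$. An attracting cycle other than those of Lemma \ref{lem.persist} would persist and make $b$ interior to $\cC$. Hence $\nu(b)=d-2$. Lying in the basin of one of these $d-2$ cycles is then an open condition, so some critical point $c$ lies in none of them. It follows that all critical points are simple, and that each cycle of immediate basins contains exactly one of them. We call these $d-2$ critical points \emph{passive}.

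\begin{definition}
A parameter $b\in\cB\setminus\cE$ is \textbf{ordinary} if $f_b$ has no irrationally neutral cycle.
\end{definition}

For ordinary $b$, all other cycles are repelling, and the Fatou set consists of the basins of $\infty$ and of the $d-2$ cycles. The point $c$ lies in the Julia set and is not preperiodic.

\subsection{Stability of rays}

\begin{lemma}\label{lem.rays}
Let $b\in\cC$, and let a periodic external ray of $f_b$ land at $x$. Suppose that $x$ is repelling, or that $x$ is parabolic and $\nu(b)=d-2$. Then the closure of the ray moves holomorphically near $b$. The same holds for a periodic internal ray of an attracting basin.
\end{lemma}

\begin{proof}
This is classical \cite{DH1}. Any compact part of the ray moves with the B\"ottcher or Koenigs coordinate. Take this part long enough to contain a fundamental segment inside a linearizing disc or a repelling petal at $x$. That disc or petal moves holomorphically, by Lemma \ref{lem.persist} in the parabolic case. The rest of the ray is obtained by pulling the segment back inside it.
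\end{proof}

\section{Dynamical graphs and puzzles}\label{sec.dyn}

In this section $b$ is ordinary, $f=f_b$, $J$ is its Julia set and $v=f(c)$. We construct a family of puzzles for $f$. Either one of them is non-renormalizable and Proposition \ref{prop.nonren} applies, or $f$ is infinitely renormalizable by Proposition \ref{prop.ren}.

\subsection{Graphs, pieces and nests}

For each bounded periodic Fatou component $B$ choose a closed set $t_B\subset\ol B$ as follows.
\begin{itemize}
\item If $B$ is parabolic, $t_B$ is the closure of a petal that is a right half-plane in the Fatou coordinate.
\item If $B$ is attracting, $t_B$ is a closed round disc in the Koenigs or B\"ottcher coordinate, together with the closure of one internal ray fixed by the return map. In the Koenigs case, this ray is obtained by pulling back an invariant logarithmic spiral that misses the critical orbit. Like a periodic external ray, it lands at a periodic point.
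\end{itemize}
We arrange that $f(t_B)\subset t_{f(B)}$ and that the critical orbits miss the boundaries of the petals and discs. For an integer $m$, let the \emph{trap} $T_B$ be the closure of the component of $B\cap f^{-m}(\bigcup_{B'}t_{B'})$ containing $B\cap t_B$. It is a closed Jordan domain, with finitely many disjoint arcs attached if $B$ is attracting, and $f(T_B)\subset T_{f(B)}$. Fix $m$ so large that the passive critical values are interior to the traps and $f^m$ has degree at least two on each trap. Then each $T_B\cap J$ is a finite set of at least two preperiodic points. Let $E$ be the closed exterior of a fixed equipotential.

\begin{definition}
Let $Y$ be the union of the sets $T_B\cap J$ and of finitely many repelling cycles, at each point of which at least two external rays land. The \textbf{graph} $Z$ is the union of $E$, the traps, $Y$, and all external rays landing on $Y$. Put $Z^n=f^{-n}(Z)$. The components of $\C\setminus Z^n$ are the \textbf{pieces} of depth $n$, and the points of $Z^n\cap J$ are \textbf{vertices}.
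\end{definition}

We have $f(Z)\subset Z$, and the orbit of $c$ misses $Z$. The set $Z\cup\{\infty\}$ is a connected finite union of closed discs and arcs. It has no cut point, because each trap is tied to $E$ at two or more vertices and each other vertex is tied to $E$ by two or more rays. So the pieces of depth $0$ are Jordan domains \cite{Wh}. No critical orbit meets their boundaries. This gives the first of the following facts.
\begin{itemize}
\item[(P1)] There are finitely many pieces of each depth. They are Jordan domains, and any two are nested or disjoint. The map $f$ sends a closed piece of depth $n+1$ onto a closed piece of depth $n$. It does so with degree two if the piece contains $c$, and homeomorphically otherwise. Distinct components of $f^{-k}(P)$, for a piece $P$, have disjoint closures.
\item[(P2)] There are finitely many vertices of each depth, all preperiodic. The set $\partial Z^n$ is a finite union of points and open analytic arcs. Every point of the Fatou set is interior to $Z^n$ for large $n$.
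\item[(P3)] If $z\in J$ is not preperiodic, then $\omega(z)$ is infinite. Indeed, an orbit in $J$ can converge to a repelling or parabolic cycle only by landing on it.
\end{itemize}

Write $P_n(z)$ for the piece of depth $n$ containing $z$. A \emph{nest} is a decreasing sequence $\mathbf Q=(Q_n)_{n\geq0}$ of pieces, $Q_n$ of depth $n$. Its image $f\mathbf Q$ is the nest $(f(Q_{n+1}))_n$. By (P1) and (P2), $X(\mathbf Q)=\bigcap\ol{Q_n}$ is a point or a full continuum, is contained in $J$, and satisfies $f(X(\mathbf Q))=X(f\mathbf Q)$.

The graph $Z$ is \textbf{renormalizable} if the \emph{critical nest} $(P_n(c))_n$ is periodic. The period of this nest is then the \emph{period} of $Z$.

Let $x$ be a vertex and $n$ be large. By (P1), $f^n$ is injective on the set of pieces of depth $n$ touching $x$. Hence:
\begin{itemize}
\item[(P4)] The number of nests with $x\in X(\mathbf Q)$ is at most the largest number of pieces of depth $0$ touching a periodic point in the orbit of $x$. In particular these nests are preperiodic.
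\end{itemize}

\begin{lemma}\label{lem.area}
For $V=P_m(c)$, almost every point of $\C$ eventually enters $V\cup Z^m$.
\end{lemma}

\begin{proof}
Suppose that $z$ never does. Then $z\in J$. Discarding a countable set, assume that $z$ is not preperiodic. By (P3), a subsequence $f^{n_k}(z)$ converges to a point of some piece $Q$ of depth $m$. The pull-backs of $Q$ along the orbit of $z$ have depth at least $m$ and are not contained in $V$, so they do not contain $c$. We get inverse branches of $f^{n_k}$ on $Q$ sending $f^{n_k}(z)$ to $z$. Their limits are constant because $z\in J$. Since $Q$ contains a disc in the Fatou set, Koebe's theorem shows that $z$ is not a density point of $J$.
\end{proof}

\subsection{Non-renormalizable graphs}

In this subsection $Z$ is not renormalizable.

\begin{lemma}\label{lem.vertex}
If $X(\mathbf Q)$ contains a vertex $x$, then $X(\mathbf Q)=\{x\}$.
\end{lemma}

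\begin{proof}
By (P4) we may assume that an iterate $g=f^p$ fixes $\mathbf Q$ and $x$, and that $g'(x)=1$ if $x$ is parabolic. The critical nest is not in the cycle of $\mathbf Q$. So for some large $n$ the map $g:\ol{Q_{n+p}}\to\ol{Q_n}$ is a homeomorphism, and $x\in\partial Q_n$. Its inverse $\gamma$ maps $Q_n$ into itself and coincides near $x$ with the local inverse of $g$.

Suppose that $X=X(\mathbf Q)$ is not a point. Then it contains non-preperiodic points $w$ arbitrarily close to $x$, and these lie in $Q_n$. Since $w\in J$, it lies in a small linearizing disc or repelling petal at $x$. So $\gamma^k(w)\to x$. As $x\in\partial Q_n$, normality and Hurwitz's theorem give $\gamma^k\to x$ locally uniformly on $Q_n$.

The $g$-orbit of $w$ stays in $X$. By (P3) it accumulates at a point of $X$ that is not a vertex of depth $n$, hence at a point of $Q_n$. Along the corresponding subsequence, $w=\gamma^k(g^k(w))\to x$. This is a contradiction.
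\end{proof}

\begin{corollary}\label{cor.inside}
Let $P$ be a piece and $S\subset P\cap J$ be compact. Then every sufficiently deep piece meeting $S$ is compactly contained in $P$.
\end{corollary}

\begin{proof}
Otherwise K\"onig's lemma gives a nest such that $X(\mathbf Q)$ meets both $S$ and $\partial P$. The points of $J\cap\partial P$ are vertices, so this contradicts Lemma \ref{lem.vertex}.
\end{proof}

\begin{propx}\label{prop.nonren}
One of the following holds.
\begin{itemize}
\item[(i)] There are pieces $Q'\Subset Q$, with $Q$ of depth $m$, and infinitely many $n$ such that $f^n(v)\in Q'$ and $f^n:P_{m+n}(v)\to Q$ is conformal.
\item[(ii)] The orbit of $v$ enters every piece containing $c$. Moreover there are a piece $V\ni c$ and pieces $U_0\ni c,U_1,\dots,U_l\Subset V$, with disjoint closures, with these properties. The first return map $F$ to $V$ sends $U_0$ onto $V$ with degree two and each other $U_i$ onto $V$ conformally. The $F$-orbit of $c$ stays in $\bigcup U_i$.
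\end{itemize}
\end{propx}

\begin{proof}
Suppose first that the orbit of $v$ avoids some $P_m(c)$. By (P3) it accumulates at a point of a piece $Q$ of depth $m$. By Corollary \ref{cor.inside} it enters some piece $Q'\Subset Q$ infinitely often. No pull-back of $Q$ along this orbit contains $c$, so (i) holds.

Now suppose that the orbit enters every $P_m(c)$. It then enters each infinitely often, since the critical nest is not periodic. We first find a piece $V\ni c$ with
\begin{equation}\label{eq.nice}
f^j(\partial V)\cap\ol V=\emptyset\quad\text{for all }j\geq1.
\end{equation}
Choose $k$ with $P_k(c)\Subset P_0(c)$. Take $s$ with $f^s(c)\in P_k(c)$, and put $V=P_{s+k}(c)$. Then $f^s(\ol V)\subset P_0(c)$, so $\ol V$ misses $Z^s$. This gives (\ref{eq.nice}) for $j\geq k$, because $f^j(\partial V)\subset Z^s$. For $1\leq j<k$, the nests of $c$ and $f^j(c)$ are different. By Corollary \ref{cor.inside}, $f^j(\ol V)\cap\ol V=\emptyset$ for these $j$ once $s$ is large. This proves (\ref{eq.nice}). Let $m$ be the depth of $V$.

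The components of the domain of the first return map to $V$ are pieces. By (\ref{eq.nice}) and (P1), they are compactly contained in $V$ and have disjoint closures. The component $U_0\ni c$ is mapped with degree two, and the others conformally. If the orbit of $v$ meets only finitely many of them, (ii) holds.

Otherwise it meets components $U\neq U_0$ with arbitrarily large return time $r$. Let $s\geq0$ be minimal with $f^s(v)\in U$. No pull-back of $U$ along $v,\dots,f^{s-1}(v)$ contains $c$, for the next one would contain $v$ and give an earlier entry. Hence $f^{s+r}:P_{m+s+r}(v)\to V$ is conformal.

Let $n\geq s+r$ be minimal with $f^n(v)\in U_0$, and pull $V$ back from time $n$ to a time $i<n$. For $i<s+r$ the pull-back is contained in one of the previous ones, so it misses $c$. For $i\geq s+r$, a pull-back containing $c$ would lie in $U_0$, contrary to the choice of $n$. Thus (i) holds with $Q=V$ and $Q'=U_0$.
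\end{proof}

In case (ii), restrict $F$ to $\bigcup U_i$ and put $K_F=\bigcap_nF^{-n}(V)$. The next lemma is due to Branner and Hubbard \cite{BH2} in their setting. We include the proof.

\begin{lemma}\label{lem.BH}
Every quasiconformal embedding of $\hat\C\setminus K_F$ in $\hat\C$ extends quasiconformally to $\hat\C$.
\end{lemma}

\begin{proof}
For $z\in K_F$, let $W_n(z)$ be the component of $F^{-n}(V)$ containing $z$, and put $w_n(z)=1/\deg(F^n|W_n(z))$. Choose a Jordan domain $V'\Subset V$ containing all $\ol{U_i}$, and put $A=V\setminus\ol{V'}$. The sets $F^{-n}(A)$ are disjoint. The critical values of $F^n$ lie in $V'$, so $W_n(z)\cap F^{-n}(A)$ is an annulus of modulus $w_n(z)\operatorname{mod}A$. By (T3) it suffices to prove that $\sum_nw_n(z)=\infty$ for every $z\in K_F$.

Write $W_n=W_n(c)$. Call $n$ a \emph{child} of $k<n$ if $F^{n-k}$ maps $W_n$ onto $W_k$ with degree two. Then $w_n(c)=w_k(c)/2$, and $n$ is the child of at most one $k$.

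Every $k$ has two children. The first return $g=F^p:W_{k+p}\to W_k$ gives one. If the $g$-orbit of $c$ stayed in $W_{k+p}$, the sets $g^{-i}(W_k)$ would all be connected and the critical nest would be periodic. So let $j\geq1$ be minimal with $g^j(c)\notin W_{k+p}$. Let $D\ni g^j(c)$ be the component of the domain of the first return to $W_k$. It is disjoint from $W_{k+p}$ and returns conformally. For $0<i<j$, its pull-back under $g^{j-i}$ to $g^i(c)$ misses $c$, because $g^{j-i}(c)\in W_{k+p}$. So its pull-back to $c$ gives a second child.

Each generation of descendants of $0$ therefore contributes at least $1$ to $\sum w_n(c)$, and this sum diverges.

Now let $z\in K_F$. If its orbit avoids some $W_k$, then $w_n(z)\geq2^{-k}$ for all $n$. Otherwise let $l_k\geq0$ be its first entry time to $W_k$. Then $F^{l_k}:W_{k+l_k}(z)\to W_k$ is conformal, so $w_{k+l_k}(z)=w_k(c)$. The integers $k+l_k$ are strictly increasing. In both cases the sum diverges.
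\end{proof}

\subsection{Renormalizable graphs}

Choose graphs $Z_1\subset Z_2\subset\cdots$ such that every graph is contained in one of them. If they are renormalizable, let $p_j$ be the period of $Z_j$ and $X_j$ the intersection of the closures of its critical nest. Then $p_j$ divides $p_{j+1}$, $X_{j+1}\subset X_j$ and $f^{p_j}(X_j)=X_j$.

\begin{propx}\label{prop.ren}
Suppose that all graphs are renormalizable. Then $p_j\to\infty$, and for large $j$:
\begin{itemize}
\item[(a)] $X_j$ is the filled Julia set of a quadratic-like restriction of $f^{p_j}$;
\item[(b)] two external rays of period at least $p_j$ land at a common repelling point and separate $c$ from $f^{p_j}(c)$.
\end{itemize}
\end{propx}

\begin{proof}
Suppose that $p_j=p$ for all large $j$, and put $g=f^p$ and $X=\bigcap X_j$. This is a full continuum in $J$ with $g(X)=X$. It is non-degenerate because it contains $c$ and $g(c)$. By (T1) it contains a fixed point $\alpha$ of $g$ at which the landing rays are permuted non-trivially. These rays belong to some $Z_j$, so $X\setminus\{\alpha\}$ lies in a single sector between them. But $g$ sends the points of that sector near $\alpha$ into another sector. This contradiction shows that $p_j\to\infty$.

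All graphs coincide near the parabolic periodic points. By (P4), the period of a periodic nest touching such a point is therefore bounded independently of the graph. So for large $j$, $X_j$ contains no parabolic periodic point. Fix such a $j$ and put $p=p_j$, $g=f^p$.

For large $n$, the map $g:\ol{P_{n+p}(c)}\to\ol{P_n(c)}$ has degree two, and so do its restrictions to the deeper critical pieces. Hence $g^{-1}(X_j)\cap\ol{P_{n+p}(c)}=X_j$. By (P1), $X_j$ is a component of $g^{-1}(X_j)$. Now (T2) gives (a).

Straighten this restriction \cite{DH2}. Both of its fixed points are repelling. One of them, $\alpha$, separates $c$ from $g(c)$ in $X_j$, and $g$ permutes transitively the accesses to $\alpha$ from $\C\setminus X_j$. Some external ray of $f$ lands at $\alpha$, and its images under $g$ then occupy all these accesses. So two of them separate $c$ from $g(c)$.

These rays do not belong to $Z_j$, since $c$ and $g(c)$ lie in one piece. So the periodic point $\alpha$ is not a vertex for $Z_j$, and it lies in all pieces of the critical nest. Its period is then a multiple of $p$, which proves (b).
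\end{proof}

\section{Passing to the parameter space}\label{sec.par}

Fix an ordinary parameter $b$ and a graph $Z$ for $f=f_b$. Near $b$ the critical points are holomorphic functions of $a$. Let $c_a$ be the continuation of $c$, and $v_a=f_a(c_a)$.

\subsection{Parameter puzzles}

\begin{lemma}\label{lem.motion}
On some disc $\Delta\ni b$ there is a holomorphic motion $h_a:Z\to Z_a$ with $h_a\circ f=f_a\circ h_a$. It is conformal on the interior of $Z$, is given on $E$ by the B\"ottcher coordinates, and preserves the passive critical values. For each $n$, the set $\{a\in\Delta\cap\cB;\ f_a^n(v_a)\in Z_a\}$ is a finite subset of $\cE$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.persist}, the Koenigs, B\"ottcher and Fatou coordinates depend holomorphically on $a$. Normalize them to be independent of $a$ on the passive critical orbits. They define a motion of $E$ and of the discs and petals. Lemma \ref{lem.rays} gives the motion of the periodic rays. The rest of $Z$ is obtained by finitely many pull-backs. These move holomorphically near $b$, because the passive critical orbits follow the motion and the orbit of $v$ misses $Z$.

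For $a\in\Delta\cap\cB$, the orbit of $v_a$ neither escapes nor enters the basin of one of the $d-2$ cycles. So it can meet $Z_a$ only in $h_a(Y)$. The last assertion follows from Lemma \ref{lem.finite}.
\end{proof}

\begin{definition}
The \textbf{parameter piece} $\cP_n$ is the component containing $b$ of the open set $\{a\in\Delta;\ f_a^n(v_a)\notin Z_a\}$.
\end{definition}

\begin{lemma}\label{lem.lift}
The pieces $\cP_n$ decrease and are simply connected. Over $\cP_n$, the motion $h$ extends to a motion of $Z^{n+1}$ onto $f_a^{-n-1}(Z_a)$ that commutes with the dynamics. This is the restriction of a holomorphic motion of $\C$ sending $c$ to $c_a$.
\end{lemma}

\begin{proof}
The pieces decrease because $Z_a$ is forward invariant. Take a Jordan curve in $\cP_n$. For $z\in Z$, the function $a\mapsto f_a^n(v_a)-h_a(z)$ has no zero on the curve. Its number of zeros inside is locally constant in $z$ and vanishes for large $z$. As $Z$ is connected, it always vanishes. So the inside of the curve lies in $\cP_n$.

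Assume by induction that $Z^n$ moves over $\cP_n$. There $v_a\notin f_a^{-n}(Z_a)$, so we can add the point $v$ to the motion. Extend the result to $\C$ by S\l odkowski's theorem \cite{Sl}. The extension preserves all critical values, so it lifts under $f$ and $f_a$ to a holomorphic motion of $\C$. By uniqueness of lifts, the lifted motion agrees with $h$ on $Z^n$. It has the required properties.
\end{proof}

\subsection{Rigidity}

\begin{propx}\label{prop.rigid}
Suppose that $Z$ is not renormalizable, and let $\tilde b\in\bigcap_n\cP_n$. Then $h_{\tilde b}$ extends to a quasiconformal conjugacy of $\C$ between $f$ and $\tilde f=f_{\tilde b}$.
\end{propx}

\begin{proof}
Write $h=h_{\tilde b}$. By Lemma \ref{lem.lift}, $h$ is defined on every $Z^n$ and is conformal on its interior, and each $h|Z^n$ extends to a quasiconformal homeomorphism of $\C$. This gives a bijection $P\mapsto\tilde P$ between the pieces of $f$ and $\tilde f$. It commutes with the dynamics and respects the nests of $c$ and $\tilde c=c_{\tilde b}$. Call a homeomorphism $\ol P\to\ol{\tilde P}$ \emph{marked} if it equals $h$ on $\partial P$.

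If $c\notin P$, a marked map on $f(P)$ lifts to a marked map on $P$. The same is true if $c\in P$ and the map sends $v$ to $\tilde v=v_{\tilde b}$, because one of its two lifts equals $h$ on $\partial P$. Lifting does not change the dilatation. By (P2), quasiconformal maps that fit continuously along $\partial Z^n$ glue to a quasiconformal map.

\medskip\noindent\textbf{Step 1.} \emph{There is $K$ such that $P_m(c)$ carries a marked $K$-quasiconformal map for arbitrarily large $m$.}

In case (i) of Proposition \ref{prop.nonren}, fix a marked quasiconformal map on $Q$. For the times $n$ given there, we have $f^n(v)\in Q'\Subset Q$ and $\tilde f^n(\tilde v)\in\tilde Q'\Subset\tilde Q$. So we can modify the map on a fixed compact subset of $Q$, with dilatation bounded independently of $n$, so that it sends $f^n(v)$ to $\tilde f^n(\tilde v)$. Its lift to $P_{m+n}(v)$ sends $v$ to $\tilde v$, and therefore lifts to $P_{m+n+1}(c)$.

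In case (ii), let $n_0$ be the largest depth of the $U_i$. Let $H_a$ be a holomorphic motion of $\C$ over $\cP_{n_0}$ that extends the motion of $Z^{n_0}$. It defines maps $F_a:\bigcup U_{i,a}\to V_a$. Given $j$, take $n$ so large that the first $j$ iterates of $c_a$ under $F_a$ lie in $\bigcup U_{i,a}$ for all $a\in\cP_n$. Then $F_a^j$ is unbranched over $\ol{V_a}\setminus\bigcup U_{i,a}$, and the motion $H$ of this set lifts over $\cP_n$.

By uniqueness of lifts, these motions agree with $h$ on the boundaries of the pieces $W_j(z)$. So they fit with each other, and with $H$ outside $V$. At $a=\tilde b$ they form an embedding of $\C\setminus K_F$ whose dilatation is bounded by that of $H_{\tilde b}$. By Lemma \ref{lem.BH} it extends quasiconformally to $\C$. Its restrictions to the pieces $W_j(c)$ are the required maps.

\medskip\noindent\textbf{Step 2.} \emph{If $V=P_m(c)$, $m\geq1$, carries a marked $K$-quasiconformal map $\psi$, then $h|Z^m$ has a $K$-quasiconformal extension to $\C$.}

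Let $\Phi_0$ be any quasiconformal extension that equals $\psi$ on $V$, and let $K'$ be its dilatation. Define $\Phi_{j+1}$ to be $h$ on $Z^m$ and $\psi$ on $V$. On every other piece $P$ of depth $m$, define it as the lift of the marked map $\Phi_j|f(P)$. All the $\Phi_j$ are $K'$-quasiconformal. At almost every point that enters $V\cup Z^m$ within $j$ steps, the dilatation of $\Phi_j$ is at most $K$. By Lemma \ref{lem.area}, the upper limit of the dilatations is at most $K$ almost everywhere. So any limit of the $\Phi_j$ is $K$-quasiconformal \cite[IV.5]{LV}.

\medskip\noindent\textbf{Step 3.} Let $m\to\infty$ and pass to a limit of these extensions. It is $K$-quasiconformal and equals $h$ on the dense set $\bigcup Z^m$. So it is a conjugacy.
\end{proof}

\begin{corollary}\label{cor.rigid}
If $Z$ is not renormalizable, then $\bigcap_n\cP_n$ contains no regular parameter $\tilde b\in\cB$ other than $b$.
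\end{corollary}

\begin{proof}
Suppose that it does, so that $\tilde f\neq f$. Let $\mu$ be the Beltrami coefficient of the inverse of the conjugacy. It is $\tilde f$-invariant, and vanishes near $\infty$ and near the attracting cycles. For $|t|<1/\|\mu\|_\infty$, integrate $t\mu$ with the normalization $z+O(1/z)$ at $\infty$. This gives a holomorphic disc in $\cV^\circ$ consisting of maps with connected Julia sets. It passes through $\tilde f$ at $t=0$ and through $f$ at $t=1$, so it is not constant. Since $\tilde b$ is regular, the open mapping theorem makes $\tilde b$ interior to $\cC$, a contradiction.
\end{proof}

\section{Local connectivity}\label{sec.loc}

A \textbf{limit continuum} is a non-degenerate Hausdorff limit $\cX$ of pairwise disjoint continua $\cX_k\subset\cB$. We use two remarks repeatedly.

First, a finite set meets only finitely many $\cX_k$. Second, limit continua can be \emph{localized}. Let $D$ be a small closed disc around $b\in\cX$, and take $b_k\in\cX_k$ tending to $b$. The component of $\cX_k\cap D$ containing $b_k$ reaches $\partial D$. A subsequence of these components converges to a limit continuum $\cX'\subset\cX\cap D$ containing $b$.

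\begin{lemma}\label{lem.top}
Let $L$ be a continuum with $\partial L\subset\cB$. If $L$ is not locally connected at $b$, then $b$ belongs to a limit continuum contained in $L$.
\end{lemma}

\begin{proof}
There are a small closed disc $D$ around $b$ and points $a_k\to b$ lying in distinct components $C_k$ of $L\cap D$, all different from the component $C_0$ of $b$. All these components reach $\partial D$. Let $\Omega_k$ be the component of $D\setminus C_k$ containing $C_0$, and let $\cX_k$ be its boundary in $D$. Both $\Omega_k$ and $D\setminus\Omega_k$ are connected, so $\cX_k$ is connected by the unicoherence of $D$. It is contained in $C_k\cap\partial L$. It meets $\partial D$ and the segment $[b,a_k]$, since each of these meets both $\Omega_k$ and $C_k$. Pass to a convergent subsequence.
\end{proof}

The Main Theorem rests on the following statement, proved in the next three subsections.

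\begin{propx}\label{prop.key}
Every point of a limit continuum is ordinary, and all its graphs are renormalizable.
\end{propx}

\subsection{Irrationally neutral case}

\begin{lemma}\label{lem.neutral}
No map in a limit continuum $\cX$ has an irrationally neutral cycle.
\end{lemma}

\begin{proof}
Suppose that $b\in\cX$ has one, of period $k$. Let $\rho(a)$ be its multiplier for $a$ near $b$. Outside $\cC$, every critical orbit escapes or converges to a cycle, so there are no irrationally neutral cycles. Hence $\rho$ is not constant. On $\cB$ near $b$ we have $|\rho|\geq1$, since an additional attracting cycle occurs only in the interior of $\cC$.

Define $r:\cB\to\partial\D$ near $b$ as follows. If $|\rho(a)|=1$, put $r(a)=\rho(a)$. If $|\rho(a)|>1$, put $r(a)=e^{2\pi i\theta}$, where $\theta\in\mathbb Q/\mathbb Z$ is the rotation number of the rays at the cycle. By Lemma \ref{lem.rays}, $r$ is locally constant where $|\rho|>1$. There (T4) gives
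\[|\log\rho-2\pi i\theta|^2\leq2k\log d\cdot\log|\rho|\]
for a suitable logarithm. So $r$ is continuous. If $\zeta$ is not a root of unity, then $r^{-1}(\zeta)\subset\rho^{-1}(\zeta)$ is finite.

Localize $\cX$ at $b$, so that $r$ takes its values in a small arc. Since $r^{-1}(r(b))$ is finite, $r(\cX)$ is a non-degenerate arc. Choose $\zeta$ in its interior that is not a root of unity. The arcs $r(\cX_j)$ converge to $r(\cX)$, so almost all of them contain $\zeta$. Then infinitely many $\cX_j$ meet the finite set $r^{-1}(\zeta)$, a contradiction.
\end{proof}

\subsection{Non-renormalizable case}

\begin{lemma}\label{lem.const}
Let $b$ be an ordinary point of a limit continuum $\cX$, and let $Z$ be a graph for $f_b$. After localizing $\cX$ in $\Delta$, we have $\cX\setminus\cE\subset\bigcap_n\cP_n$. Moreover $Z$ is renormalizable.
\end{lemma}

\begin{proof}
Fix $n$. For large $k$, the continuum $\cX_k$ meets $\cP_n$ and misses the finite set of Lemma \ref{lem.motion}. So $\cX_k\subset\cP_n$, and $\cX\subset\ol{\cP_n}$. A point of $\cX\setminus\cE$ satisfies $f_a^n(v_a)\notin Z_a$, so it belongs to $\cP_n$.

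Since $\cX$ is uncountable and $\cE$ is countable, $\cX\setminus\cE$ contains a regular parameter other than $b$. By Corollary \ref{cor.rigid}, $Z$ is renormalizable.
\end{proof}

\subsection{Misiurewicz and parabolic case}

\begin{lemma}\label{lem.sep}
Let $b$ be ordinary, with all graphs renormalizable. Let $e\in\cC$ be such that all critical orbits of $f_e$ converge to cycles. Then there is a relatively open set $O\subset\cC$ with $b\in O$ and $e\notin\ol O$, whose boundary in $\cC$ is finite. At each point of this boundary, either a critical point lands on a repelling cycle, or there is a parabolic basin of period greater than $N_0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the limit cycles of the critical orbits of $f_e$. It contains all parabolic cycles of $f_e$. Let $N$ be a common multiple of the periods of the cycles in $\Omega$. Fix $j$ so large that
\begin{itemize}
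\item Proposition \ref{prop.ren} applies to $f=f_b$ and $p=p_j$;
\item $\gcd(p_i,N)=\gcd(p,N)$ for all $i\geq j$;
\item $p$ exceeds $N_0$ and the periods of all rays of $f_e$ landing on $\Omega$.
\end{itemize}
Let $s,t$ be the angles of the rays in Proposition \ref{prop.ren}(b). Their closures cut the plane into sectors $S\ni c$ and $S'\ni f^p(c)$. Take $i>j$ such that $Z_i$ contains both rays, and put $p'=p_i$. The critical nest of $Z_i$ has period $p'$, so for all $k\geq0$,
\begin{equation}\label{eq.itin}
f^{kp'}(c)\in S,\qquad f^{kp'+p}(c)\in S'.
\end{equation}

Let $O_I$ be the set of $a\in\cC$ for which the rays of angles $s,t$ land at a common repelling point, and some critical point of $f_a$ satisfies (\ref{eq.itin}) for $0\leq k\leq I$. Here the sectors are those of $f_a$ with the same external angles. This set contains $b$, and it is open in $\cC$ by Lemma \ref{lem.rays}.

Let $a$ be a boundary point of $O_I$ in $\cC$. If one of the two rays lands at a parabolic point, the basins of that point have the same period as the ray, which exceeds $N_0$. Otherwise both rays land at repelling points, and these coincide by Lemma \ref{lem.rays}. Some critical point then satisfies (\ref{eq.itin}) with closed sectors for $k\leq I$. Since $a\notin O_I$, one of these iterates is the landing point. In both cases $a$ lies in a set $\cE_{N'}$ independent of $a$, so the boundary is finite. By the choice of $p$, it does not contain $e$.

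It remains to find $I$ with $e\notin O_I$. If there is none, a single critical point $c'$ of $f_e$ satisfies (\ref{eq.itin}) for all $k$. Since $\gcd(p',N)$ divides $p$, there is $k_0\geq0$ with $k_0p'\equiv p\pmod N$. As $k\to\infty$, the points
\[f_e^{(k_0+kN)p'}(c')\in S\qquad\text{and}\qquad f_e^{kNp'+p}(c')\in S'\]
converge to the same point of $\Omega$. This point lies in $\ol S\cap\ol{S'}$ and does not escape, so it is the landing point of the two rays. This contradicts the choice of $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.key}]
By Lemmas \ref{lem.neutral} and \ref{lem.const}, the statement holds at every point of $\cX\setminus\cE$. Fix one such point $b$. Suppose that $e\in\cX\cap\cE$, and take $O$ from Lemma \ref{lem.sep}. For large $k$, the continuum $\cX_k$ meets $O$ and misses its boundary. So $\cX_k\subset O$, and $e\in\cX\subset\ol O$. This is a contradiction.
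\end{proof}

\subsection{Renormalizable case}

\begin{proof}[\textbf{Proof of the Main Theorem}]
The number of components of $\cC$ is finite by Lemma \ref{lem.comp}. Suppose that $L$ is not locally connected at $b$. By Lemma \ref{lem.top}, $b$ lies in a limit continuum $\cX$. By Propositions \ref{prop.key} and \ref{prop.ren}, $b$ is infinitely renormalizable. This proves (1).

For (2), fix a large $j$ and put $Z=Z_j$, $p=p_j$. The quadratic-like restriction with filled Julia set $X_j$ extends to an analytic family $g_a=f_a^p:U_a\to U$ near $b$. Choose $n$ with $\ol{P_n(c)}\subset U_b$. The corresponding piece for $f_a$ lies in $U_a$ when $a$ is near $b$. Localize $\cX$ in such a neighborhood.

By Proposition \ref{prop.key} and Lemma \ref{lem.const}, $\cX\subset\bigcap_k\cP_k$. So for $a\in\cX$ the whole $g_a$-orbit of $c_a$ stays in that piece, and the straightening $\chi(a)$ belongs to $\M$. By (T5), $\chi(\cX)$ is a continuum. If it were a point, (T5) would make $\chi$ constant near $b$. The orbit of $c_a$ would then be bounded for all $a$ near $b$, contrary to $b\in\cB$.

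All points of $\cX$ are ordinary, so the orbit of $c_a$ never converges to a cycle. Hence $\chi(\cX)$ contains no hyperbolic, parabolic or Misiurewicz parameter. It therefore meets no separation line, and lies in the fiber of $\chi(b)$. This proves (2). By (T7), it also proves that MLC implies the local connectivity of $\cC$.

Conversely, suppose that $\cC$ is locally connected. Apply (T6) near a point of $\cB\setminus\cE$. We get an embedding $\psi$ of a neighborhood of $\M$ in $\Lambda$ with $\psi(\partial\M)\subset\cB$. By Lemma \ref{lem.comp}, $\M\subset\cC':=\psi^{-1}(\cC)$. Any two nearby points of $\M$ are joined by a small arc $\gamma$ in $\cC'$. It suffices to show that $\gamma\subset\M$.

If not, $\gamma$ contains a crosscut of $\C\setminus\M$ with distinct endpoints. This crosscut cuts off a bounded domain $\Omega$, and $\Omega\subset\cC'$ by Lemma \ref{lem.comp}. For some interval of angles, $\Omega$ contains all points of $\C\setminus\M$ with small potential and with angle in that interval. By (T8) there is a wake whose angles lie in the interval. Take $w\in\partial\M$ inside this wake. A neighborhood of $w$ is contained in $\M\cup\Omega\subset\cC'$. This contradicts $\psi(w)\in\partial\cC$, and proves (3).
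\end{proof}

\subsection{Tame components and central parts}

\begin{proof}[\textbf{Proof of Corollary \ref{cor.A}}]
A component of the interior of $\cC$ that meets $\ol A$ is contained in $A$. Hence $\partial\ol A\subset\cB$. By Lemma \ref{lem.top}, the first two assertions follow if $\ol A$ contains no limit continuum.

Suppose that $b\in\ol A$ lies in a limit continuum, and take any $e\in A$. By Proposition \ref{prop.key}, Lemma \ref{lem.sep} applies and gives a set $O$. We claim that $A$ misses the boundary of $O$. No map in $A$ has a critical point landing on a repelling cycle. For maps in $\cH$, every parabolic basin has period at most $N_0$, since it attracts a critical point. The same bound holds on tame components. Indeed, parabolic cycles are persistent there \cite{MSS}, while the sets $\cE_N$ are finite. This proves the claim.

The connected set $A$ meets $O$, because $b\in\ol A$. So $A\subset O$, contrary to $e\notin\ol O$.

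Finally, let $\Lambda\cong\C$ and let $W$ be a tame component. By Lemma \ref{lem.comp}, every Jordan curve in $\cC$ bounds a disc in $\cC$. So $W$ is simply connected, and $\partial W$ is a continuum. It is locally connected by the above, so the Riemann map of $W$ extends continuously to $\ol\D$. Two radii with a common endpoint would form a Jordan curve in $\cC$ surrounding points of $\partial W\subset\cB$, which is impossible. Thus $W$ is a Jordan domain.
\end{proof}

\appendix
\section*{Appendix: quoted results}

\begin{itemize}
\item[(T1)] \cite[Theorem 7.5.2]{BFMOT}, in the case of an invariant continuum. Let $g$ be a polynomial with connected Julia set. Let $X\subset J(g)$ be a non-degenerate full continuum with $g(X)=X$, whose fixed points are all repelling or parabolic. Then some external ray landing at a fixed point in $X$ is not fixed by $g$.

\item[(T2)] \cite[Theorem B]{BOPT}. Let $g$ be a polynomial and $X$ a full continuum with $g(X)=X$. Suppose that $X$ is a component of $g^{-1}(X)$ and contains no attracting or parabolic periodic point. Then $X$ is the filled Julia set of a polynomial-like restriction of $g$.

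\item[(T3)] \cite[Theorem 2.16]{Mc1} and \cite{AB}. Let $E_1,E_2,\dots$ be disjoint sets, each a finite union of disjoint unnested annuli. Suppose that each annulus of $E_{n+1}$ is nested in one of $E_n$, and that the sum of moduli diverges along every nested sequence. Let $K$ be the set of points surrounded by an annulus of every $E_n$. Then $K$ has absolute area zero, so every conformal embedding of $\hat\C\setminus K$ is a M\"obius map. The hypothesis is quasiconformally invariant. By the measurable Riemann mapping theorem, every quasiconformal embedding of $\hat\C\setminus K$ therefore extends quasiconformally to $\hat\C$.

\item[(T4)] The Pommerenke--Levin--Yoccoz inequality \cite{Hu}. Let a polynomial of degree $D$ with connected Julia set have a repelling fixed point with multiplier $\rho$ and rotation number $p/q$. Then a branch of the logarithm satisfies $|\log\rho-2\pi ip/q|^2\leq\frac{2\log D}{q}\log|\rho|$.

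\item[(T5)] \cite[Chapter II]{DH2}. In an analytic family of quadratic-like maps, the straightening $\chi$ is continuous. For each $w\in\M$, the set $\chi^{-1}(w)$ is analytic.

\item[(T6)] \cite{Mc2}. Consider a holomorphic family of polynomials over a disc with exactly one active critical point. Suppose that this point is simple and that its orbit meets no other critical point. Then a neighborhood of $\M$ embeds in the disc, with $\partial\M$ mapped into the bifurcation locus.

\item[(T7)] \cite{Sc}. A \emph{separation line} consists of two rational parameter rays of $\M$ that either land together, or land on the boundary of one hyperbolic component and are joined by an arc through it. It meets $\M$ only at hyperbolic, parabolic or Misiurewicz parameters. The \emph{fiber} of $w\in\M$ is the set of points of $\M$ that no separation line separates from $w$. If $\M$ is locally connected, all fibers are points.

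\item[(T8)] \cite{DH1,Sc}. Every interval of angles contains two rational angles whose parameter rays land together. The wake between them contains points of $\partial\M$.
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{AB} L. Ahlfors, A. Beurling, Conformal invariants and function-theoretic null-sets, \emph{Acta Math.} 83 (1950).
\bibitem{AKLS} A. Avila, J. Kahn, M. Lyubich, W. Shen, Combinatorial rigidity for unicritical polynomials, \emph{Ann. of Math.} 170 (2009).
\bibitem{BFMOT} A. Blokh, R. Fokkink, J. Mayer, L. Oversteegen, E. Tymchatyn, Fixed point theorems for plane continua with applications, \emph{Mem. Amer. Math. Soc.} 224 (2013); arXiv:1004.0214.
\bibitem{BOPT} A. Blokh, L. Oversteegen, R. Ptacek, V. Timorin, Quadratic-like dynamics of cubic polynomials, \emph{Comm. Math. Phys.} 341 (2016); arXiv:1305.5799.
\bibitem{BH1} B. Branner, J. H. Hubbard, The iteration of cubic polynomials I, \emph{Acta Math.} 160 (1988).
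\bibitem{BH2} B. Branner, J. H. Hubbard, The iteration of cubic polynomials II, \emph{Acta Math.} 169 (1992).
\bibitem{BuH} X. Buff, C. Henriksen, Julia sets in parameter spaces, \emph{Comm. Math. Phys.} 220 (2001).
\bibitem{DR} A. Dezotti, P. Roesch, On (non-)local-connectivity of some Julia sets, arXiv:1203.2741.
\bibitem{DH1} A. Douady, J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. Orsay, 1984--85.
\bibitem{DH2} A. Douady, J. H. Hubbard, On the dynamics of polynomial-like mappings, \emph{Ann. Sci. \'Ec. Norm. Sup.} 18 (1985).
\bibitem{Fa} D. Faught, \emph{Local connectivity in a family of cubic polynomials}, thesis, Cornell University, 1992.
\bibitem{Hu} J. H. Hubbard, Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz, in \emph{Topological Methods in Modern Mathematics}, 1993.
\bibitem{KSS} O. Kozlovski, W. Shen, S. van Strien, Rigidity for real polynomials, \emph{Ann. of Math.} 165 (2007).
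\bibitem{KvS} O. Kozlovski, S. van Strien, Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials, \emph{Proc. London Math. Soc.} 99 (2009).
\bibitem{La} P. Lavaurs, \emph{Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}, thesis, Orsay, 1989.
\bibitem{LV} O. Lehto, K. I. Virtanen, \emph{Quasiconformal Mappings in the Plane}, Springer, 1973.
\bibitem{MSS} R. Ma\~n\'e, P. Sad, D. Sullivan, On the dynamics of rational maps, \emph{Ann. Sci. \'Ec. Norm. Sup.} 16 (1983).
\bibitem{Ma} M. Martens, Distortion results and invariant Cantor sets of unimodal maps, \emph{Ergodic Theory Dynam. Systems} 14 (1994).
\bibitem{Mc1} C. McMullen, \emph{Complex Dynamics and Renormalization}, Princeton, 1994.
\bibitem{Mc2} C. McMullen, The Mandelbrot set is universal, in \emph{The Mandelbrot Set, Theme and Variations}, Cambridge, 2000.
\bibitem{Mi} J. Milnor, \emph{Dynamics in One Complex Variable}, 3rd ed., Princeton, 2006.
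\bibitem{PR} C. L. Petersen, P. Roesch, The parabolic Mandelbrot set, preprint, 2021.
\bibitem{Ro} P. Roesch, Hyperbolic components of polynomials with a fixed critical point of maximal order, \emph{Ann. Sci. \'Ec. Norm. Sup.} 40 (2007).
\bibitem{RY} P. Roesch, Y. Yin, Bounded critical Fatou components are Jordan domains for polynomials, \emph{Sci. China Math.} 65 (2022).
\bibitem{Sc} D. Schleicher, On fibers and local connectivity of Mandelbrot and Multibrot sets, \emph{Proc. Sympos. Pure Math.} 72, Part 1 (2004).
\bibitem{Sl} Z. S\l odkowski, Holomorphic motions and polynomial hulls, \emph{Proc. Amer. Math. Soc.} 111 (1991).
\bibitem{Wa} X. Wang, Hyperbolic components and cubic polynomials, \emph{Adv. Math.} 379 (2021).
\bibitem{Wh} G. T. Whyburn, \emph{Analytic Topology}, Amer. Math. Soc., 1942.
\bibitem{YZ} J. Yang, R. Zhang, Rigidity of bounded type cubic Siegel polynomials, arXiv:2311.00431.
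\bibitem{Z1} R. Zhang, Parabolic components in cubic polynomial slice $Per_1(1)$, arXiv:2210.14305.
\bibitem{Z2} R. Zhang, On dynamical parameter space of cubic polynomials with a parabolic fixed point, arXiv:2211.12537.
\end{thebibliography}

\end{document}
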